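\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\vep}{\varepsilon}
\newcommand{\bE}{\overline{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\equal}{\stackrel{\mathbf{def}}{=}}
\newcommand{\rmk}{{\bf Comment.\ }}
\newcommand{\sq}{\phantom{1}\hfill$\square$}

\begin{document}

\begin{abstract}
The subject of this paper is the Rogers--Ramanujan continued fraction
on the unit circle. Schur determined its behavior at the roots of unity
in 1917. We prove that it diverges at every other point of the circle,
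even in the sense of general convergence. The same holds for the two
Ramanujan--Selberg fractions and for Ramanujan's cubic fraction.

The approximants of all four fractions come from the values of a
Shapovalov-type functional at the nonsymmetric $q$-Hermite polynomials.
These values are finite Gauss-type sums. We bound them along suitable
best rational approximations of the argument of $q$, with no Diophantine
assumptions.

For almost all $q$ on the circle, the approximants of the
Rogers--Ramanujan fraction are shown to be dense in the Riemann sphere.
\end{abstract}

\title[Coinvariants and continued fractions]
{Nil-DAHA coinvariants and Ramanujan's continued fractions
on the unit circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{\sc Introduction}

This paper determines where on the circle $|q|=1$ the
Rogers--Ramanujan continued fraction
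$$
K(q)=1+\cfrac{q}{1+\cfrac{q^2}{1+\cfrac{q^3}{1+\cdots}}}
$$
converges. The answer is that {\em it converges exactly at the roots of
unity whose order is not divisible by $5$}. The case of roots of unity
is Schur's theorem \cite{Sch}. Our contribution is the divergence at all
other points, Theorem \ref{MAIN}.

\medskip
{\bf Earlier results.}
The fraction converges for $|q|<1$, and its behavior for $|q|>1$ is
described in \cite{ABJL}. The first points of the circle to be decided
after Schur were found by Bowman and Mc\,Laughlin \cite{BM1}. They proved
the divergence on an uncountable set of measure zero, formed by points
extremely well approximated by roots of unity. Ciolan and Neiss
\cite{CN} obtained a larger set, also of measure zero. Similar results
for other $q$-continued fractions, including those considered below, are
in \cite{BM2}. To our knowledge, the problem was open for almost all $q$,
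and for every $q=e^{2\pi i\al}$ with $\al$ a quadratic irrational.

Lubinsky \cite{Lu2} studied the fraction with the numerators $zq^n$ for
$|q|=1$. His convergence theorems concern the disc $|z|<1$, and $K(q)$
corresponds to a point of its boundary.

\medskip
{\bf Coinvariants.}
We use an idea from the theory of rank one nil-DAHA due to Cherednik
and Orr \cite{CO}. There, the nonsymmetric $q$-Hermite polynomials are
produced by creation operators. Integration against the Gaussian is
identified with an algebraic functional, the Shapovalov trace or
{\em coinvariant}, which is determined by its behavior under these
operators. The integral requires $|q|<1$, whereas the functional exists
for every $q$.

Continued fractions are not considered in \cite{CO}. We change the
defining relations of the functional in such a way that the two Pieri
rules for the $q$-Hermite polynomials become the recurrence for the
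approximants (Theorem \ref{COINV}). This works uniformly for the partial
numerators
$$
a_n=q^n+\vep_nq^{n/2},\qquad \vep_n\in\{0,1\},\quad \vep_{n+2}=\vep_n.
$$
The four choices of $\vep$ give $K(q)$, the two Ramanujan--Selberg
fractions and the cubic fraction.

For $K(q)$, the resulting formula is the polynomial identity of Schur
\cite{Sch}; see also \cite{An}. The relation of this fraction to the
symmetric $q$-Hermite polynomials goes back to Rogers; see \cite{GIS}.
We claim no novelty for identities of this kind. What is new is the
estimate that they make possible on the unit circle.

\medskip
{\bf Small denominators.}
Let $q=e^{2\pi i\al}$ and let $p/n$ be a convergent of $\al$. The inner
coefficients of the $n$th $q$-Hermite polynomial contain the factor
$(1-q^n)/(1-q^j)$. Adding the absolute values of these factors costs
$\log n$, which is too much for badly approximable $\al$.
However, the moments of a coinvariant are Gaussian. Their oscillation
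gives a power saving on each dyadic range of $|1-q^j|$ and removes the
logarithm. This is Theorem \ref{ESTIMATE}, the analytic core of the
paper. Its proof uses van der Corput's differencing and a comparison
with the nearby root of unity. The latter device is familiar from the
study of the products $\prod_j(1-q^j)$; see \cite{Lu1}.

\medskip
{\bf Limit points.}
The approximants of $K(q)$ have infinitely many limit points whenever
$|q|=1$ and $q$ is not a root of unity. For almost all such $q$ they are
dense in the Riemann sphere (Theorem \ref{DENSE}). The reason is that
rotations of order $5$ cannot preserve a plane lattice.

The G\"ollnitz--Gordon fraction, also studied in \cite{BM2}, does not
belong to our family, and we prove nothing about it.

\section{\sc Polynomial representation}

\subsection{\bf Continued fractions}
Put $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t\in\R$ to
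$\Z$. Throughout the paper $\al$ is a real irrational number and
$q^r\equal e(r\al)$ for rational $r$. We fix a function
$\vep:\Z\to\{0,1\}$ of period $2$ and set
\begin{equation}\label{fraction}
K_\vep=1+\cfrac{a_1}{1+\cfrac{a_2}{1+\cdots}}\ ,\qquad
a_n\equal q^n+\vep_nq^{n/2}\neq0.
\end{equation}
For $(\vep_0,\vep_1)=(0,0)$ this is $K(q)$. Writing $x=q^{1/2}$, the
other sequences of partial numerators are
\begin{align*}
&(1,0):\quad q,\ \ q+q^2,\ \ q^3,\ \ q^2+q^4,\ \ldots
&&\text{(Ramanujan--Selberg)},\\
&(0,1):\quad x+x^2,\ \ x^4,\ \ x^3+x^6,\ \ x^8,\ \ldots
&&\text{(Ramanujan--Selberg)},\\
&(1,1):\quad x+x^2,\ \ x^2+x^4,\ \ x^3+x^6,\ \ldots
&&\text{(cubic)}.
\end{align*}
As $\al$ varies, each of $q$ and $x$ runs over all points of the unit
circle that are not roots of unity.

\subsubsection{\sf Approximants}
Let
\begin{equation}\label{Nn}
N_n\equal\begin{pmatrix}1&a_1\\1&0\end{pmatrix}\cdots
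\begin{pmatrix}1&a_n\\1&0\end{pmatrix},\qquad N_0=\mathrm{id}.
\end{equation}
Its columns, denoted by $y_n$ and $z_n$, satisfy
\begin{equation}\label{recur}
y_n=y_{n-1}+z_{n-1},\qquad z_n=a_ny_{n-1}\qquad(n\ge1).
\end{equation}
The factors of $N_n$ act on the Riemann sphere by $w\mapsto1+a_j/w$, so
the $n$th approximant of $K_\vep$ is $f_n\equal N_n(1)$. Let $[y]$ be the
ratio of the two components of a nonzero vector $y$. Then
\begin{equation}\label{approx}
f_{n-1}=N_n(\infty)=[y_n],\qquad f_{n-2}=N_n(0).
\end{equation}

\subsubsection{\sf General convergence}
We use the chordal metric
$$
\sigma([y],[y'])=\frac{|\det(y,y')|}{|y|\,|y'|}\le1 .
$$
Following Jacobsen \cite{Ja}, $K_\vep$ {\em converges generally} to a
point $f$ of the sphere if there are sequences $v_n,w_n$ such that
$$
\liminf\sigma(v_n,w_n)>0,\qquad N_n(v_n)\to f,\qquad N_n(w_n)\to f.
$$
Convergence of $f_n$, to a finite limit or to $\infty$, implies general
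convergence; take $v_n=1$ and $w_n=\infty$. We will need the following
standard consequence of the definition.

\begin{lemma}\label{GENERAL}
If $K_\vep$ converges generally to $f$, then
$$
\min\{\sigma(f_n,f),\,\sigma(f_{n-i},f)\}\to0\quad\text{for }\ i=1,2.
$$
\end{lemma}
{\it Proof.} For any M\"obius map $N$ and any four points,
\begin{align*}
&\sigma(Nu,Nv)\,\sigma(Nu',Nw)\,\sigma(u,u')\,\sigma(v,w)\\
=\ &\sigma(Nv,Nw)\,\sigma(Nu,Nu')\,\sigma(u,v)\,\sigma(u',w).
\end{align*}
Take $N=N_n$, $v=v_n$, $w=w_n$, $u=1$, and $u'=\infty$ or $0$.
The right-hand side tends to zero. Hence so does
$\sigma(f_n,N_nv_n)\,\sigma(f_{n-i},N_nw_n)$. \sq

\subsection{\bf The functional}
\subsubsection{\sf Creation operator}
Let $\qb nj=\prod_{i=1}^j(1-q^{n+1-i})/(1-q^i)$. For $n\ge0$, the
nonsymmetric $q$-Hermite polynomials of \cite{CO} are
\begin{equation}\label{hermite}
\bE_{-n}=\sum_{j=0}^n\qb nj X^{n-2j},\qquad
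\bE_{n+1}=\sum_{j=0}^n q^j\qb nj X^{n+1-2j}.
\end{equation}
The polynomial $\bE_{-n}$ is a linear combination of the elements
$$
h_m\equal X^m+X^{-m}\quad\text{with }\ m\equiv n \bmod 2.
$$
On symmetric polynomials, the creation operator of the nil-DAHA is
proportional to the map $\Pi:X^m\mapsto q^{m/2}X^{1-m}$. One has
\begin{align}
\bE_{n+1}&=q^{n/2}\,\Pi\,\bE_{-n}&&(n\ge0),\label{create}\\
\bE_{-n}&=X^{-1}\bE_{1-n}+\bE_{n}&&(n\ge1),\label{pieri1}\\
\bE_{n+1}&=X\bE_n+q^n\bE_{1-n}&&(n\ge1).\label{pieri2}
\end{align}
In terms of (\ref{hermite}), the first formula is the symmetry
$j\leftrightarrow n-j$ of the $q$-binomial coefficients. The other two,
the Pieri rules, are the two $q$-Pascal identities.

\subsubsection{\sf Moments}
Let $c_0,c_1$ be the standard basis of $\C^2$. We claim that it extends
to a sequence $c_k\in\C^2$ $(k\in\Z)$ such that $c_{-1-k}=c_k$ and
\begin{equation}\tag{$R_k$}
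c_{k+5}=-q^{k+3}c_k\ \text{ if }\ \vep_k=0,\qquad
c_{k+3}=q^{k/2+1}c_k\ \text{ if }\ \vep_k=1
\end{equation}
for all $k$.

Put $c_2=\vep_1q^{1/2}c_0$ and use the symmetry $c_{-1-k}=c_k$ for
negative indices. For $m\ge3$, define $c_m$ by $(R_{m-5})$ if
$\vep_{m+1}=0$ and by $(R_{m-3})$ if $\vep_{m+1}=1$. This gives $(R_k)$
for all $k\ge-2$ with $\vep_k=0$ and for all $k\ge0$ with $\vep_k=1$.
The symmetry transforms $(R_k)$ into $(R_{-6-k})$ in the first case and
into $(R_{-4-k})$ in the second. The relations that remain are
\begin{align*}
&c_2=-c_{-3}\ \text{ if }\ \vep_1=0,\qquad
c_2=q^{1/2}c_{-1}\ \text{ if }\ \vep_1=1,\\
&c_1=c_{-2}\ \text{ if }\ \vep_0=1,
\end{align*}
and they hold by construction. Note that $|c_k|\le1$ for all $k$.

The moments are Gaussian in the following sense. Put
$$
(M,\kappa)=(5,\tfrac1{10}),\ (8,\tfrac3{32}),\ (3,\tfrac1{12})
\quad\text{for}\quad \vep_0+\vep_1=0,\ 1,\ 2,
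$$
respectively. Then $c_{k+M}=\omega_k\,q^{2M\kappa k}c_k$, where
$|\omega_k|=1$ and $\omega_k$ depends only on $k \bmod M$. For $M=8$, this
is obtained by composing one relation of each kind. Thus
$q^{-\kappa k^2}c_k$ is a geometric progression with a ratio of modulus
one on each class modulo $M$. Expanding the indicators of the classes in
additive characters, we obtain
\begin{equation}\label{gaussian}
c_k=\sum_{\nu=1}^{M^2}\gamma_\nu\, e(\kappa\al k^2+\xi_\nu k),\qquad
\gamma_\nu\in\C^2,\ \ |\gamma_\nu|\le1,\ \ \xi_\nu\in\R.
\end{equation}

\begin{theorem}\label{COINV}
Let $\ell:\C[X^{\pm1}]\to\C^2$ be the linear map $X^k\mapsto c_k$.

(i) {\sf (Coinvariance)} For all $m\in\Z$,
$$
\ell(X^{-1}h_m)=\ell(h_m),\qquad
\ell(X\,\Pi\, h_m)=\vep_{m+1}\,q^{1/2}\,\ell(h_m).
$$

(ii) {\sf (Approximants)} For all $n\ge0$,
$$
y_n=\ell(\bE_{-n}),\qquad z_n=\ell(\bE_{n+1}).
$$
\end{theorem}
{\it Proof.} By the symmetry of the moments, both sides of the first
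identity in $(i)$ equal $c_m+c_{m-1}$. Next,
$$
\ell(X\Pi h_m)=q^{m/2}c_{2-m}+q^{-m/2}c_{m+2}
=q^{m/2}c_{m-3}+q^{-m/2}c_{m+2}.
$$
If $\vep_{m+1}=0$, this vanishes by $(R_{m-3})$. If $\vep_{m+1}=1$, it
equals $q^{1/2}(c_m+c_{m-1})$ by $(R_{m-3})$ and $(R_{m-1})$.

Claim $(ii)$ holds for $n=0$, since $\bE_0=1$ and $\bE_1=X$. For $n\ge1$,
formula (\ref{create}) and $(i)$ give
$\ell(X\bE_n)=\vep_nq^{n/2}\ell(\bE_{1-n})$. Applying $\ell$ to
(\ref{pieri1}) and (\ref{pieri2}), we find
$$
\ell(\bE_{-n})=\ell(\bE_{1-n})+\ell(\bE_n),\qquad
\ell(\bE_{n+1})=a_n\,\ell(\bE_{1-n}).
$$
This is the recurrence (\ref{recur}). \sq
\smallskip

\rmk The model for $\ell$ is the Shapovalov trace of \cite{CO}. Its
moments are also determined by two reflections, and they are Gaussian
with $\kappa=1/12$, as for the cubic fraction. The estimates below will
use (\ref{gaussian}) only through the fact that $\kappa$ is rational and
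different from $1/8$.

\section{\sc Gauss-type sums}

In this section, the implied constants and the constants $C$ depend at
most on the rational numbers $\rho$ and $\tau$ appearing in the
statements. They do not depend on $\al$, $n$ or $\xi$.

\subsection{\bf Preparations}
\subsubsection{\sf Convergents}
Let $b_1,b_2,\ldots$ be the partial quotients of $\al$ and $p_k/n_k$ its
convergents. Fix a convergent $p/n=p_k/n_k$ with $n\ge2$, and put
\begin{equation}\label{param}
\de\equal n\al-p,\qquad \theta\equal n|\de|,\qquad
A\equal2+\max_{1\le i\le k}b_i.
\end{equation}
Then $\theta<1/b_{k+1}\le1$. Recall from \cite{Kh} that
$$
\|h\al\|\ge|n_i\al-p_i|>\frac1{n_i+n_{i+1}}
\quad\text{for }\ 0<|h|<n_{i+1}.
$$
Using this for $i=k-1$ and for the index $i$ with $n_i\le|h|<n_{i+1}$, we
obtain
\begin{equation}\label{dioph}
\|h\al\|>|\de|,\quad \|h\al\|>\frac1{2n},\quad
\|h\al\|>\frac1{A|h|}\qquad\text{for }\ 0<|h|<n.
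\end{equation}
In particular, the points $j\al\in\R/\Z$ for $n$ consecutive integers $j$
are $\frac1{2n}$-separated, and
\begin{equation}\label{squares}
\sum_{0<j<n}\de^2\,\|j\al\|^{-2}\ll\theta^2.
\end{equation}

\subsubsection{\sf Counting points}
Let $1/4<Y\le n$. By a {\em $Y$-function} we mean a function
$g:\R/\Z\to\C$ supported in $\|t\|\le Y/n$, with $|g|\le1$ and with
Lipschitz constant at most $n/Y$.

Let $I$ be a set of $L$ consecutive integers, let $t\in\R$, and let
$\mathcal N$ be the number of $j\in I$ with $\|j\al+t\|\le Y/n$. The last
two inequalities in (\ref{dioph}) give
\begin{equation}\label{count}
\mathcal N\ll Y\ \text{ if }\ L\le4n,\qquad
\mathcal N\ll1+\frac{ALY}{n}\ \text{ if }\ L\le n.
\end{equation}
Consequently, for a $Y$-function $g$ and any $u\in\R$,
\begin{equation}\label{shift}
\sum_{j\in I}|g(j\al+t+u)-g(j\al+t)|\ll n\|u\|\qquad\text{if }\ L\le4n.
\end{equation}

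When $Y>1$, Dirichlet's theorem provides coprime integers $r_0,d$ with
\begin{equation}\label{step}
|d\al-r_0|\le\frac{\sqrt Y}{n},\qquad
\frac{n}{A\sqrt Y}\le d\le\frac n{\sqrt Y}.
\end{equation}
The lower bound for $d$ follows from (\ref{dioph}), since $0<d<n$.

\subsection{\bf Cancellation}
There are two sources of cancellation: the parity of the cotangent and
the quadratic phase.

\begin{lemma}\label{ODD}
Let $g$ be an odd $Y$-function, $t\in\{0,\frac12\}$ and $0<J\le n$. Let
$j$ run either over $\Z$ or over $\frac12+\Z$. Then
$$
\sum_{0<j\le J}g(j\al+t)\ll\min\{Y,\,A\sqrt Y\}.
$$
\end{lemma}
{\it Proof.} The bound $O(Y)$ is (\ref{count}), so we may assume that
$Y>1$. Take $d$ from (\ref{step}). For $0\le i<d$, the point $i\al$ is
within $1/d$ of $ir_0/d$. Hence there is an integer $h\in[J,J+d)$ with
$\|h\al\|\le2/d$.

Let $S$ be the sum of $g(j\al+t)$ over $0<j<h$. By (\ref{count}), it
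differs from the sum in question by $O(1+AdY/n)=O(A\sqrt Y)$. The
substitution $j\mapsto h-j$ preserves the range of $S$. Since $g$ is odd
and $2t\in\Z$,
$$
2S=\sum_{0<j<h}\bigl(g(j\al+t)-g(j\al+t-h\al)\bigr).
$$
By (\ref{shift}), this is $O(n/d)=O(A\sqrt Y)$. \sq

\begin{lemma}\label{QUAD}
Let $\phi(j)=\rho\al j^2+\xi j$, where $\rho\neq0$ is rational and $\xi$
is real. For any $Y$-function $g$ and any interval of integers
$I\subset[0,n]$,
$$
S\equal\sum_{j\in I}e(\phi(j))\,g(j\al)\ll A\,Y^{5/6}.
$$
\end{lemma}
{\it Proof.} Since $S\ll Y$, we may assume that $Y\ge A^6$ and that $Y$
exceeds any given constant depending on $\rho$. Choose a positive integer
$D$ with $2\rho D\in\Z$, take $d$ from (\ref{step}), and put
$$
T=\lfloor Y^{1/3}\rfloor,\qquad s_t=tDd\quad(0\le t<T).
$$
Then $s_t\ll nY^{-1/6}$, so that $s_t\le n$, and
$\|s_t\al\|\ll Y^{5/6}/n$.

By (\ref{count}), replacing $j$ by $j+s_t$ in the summand changes $S$ by
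$O(AY^{5/6})$. By (\ref{shift}), we may then replace $g(j\al+s_t\al)$ by
$g(j\al)$ at the cost of $O(Y^{5/6})$. Averaging over $t$,
$$
S=\sum_{j\in I}g(j\al)\,U_j+O(AY^{5/6}),\qquad
U_j\equal\frac1T\sum_{t=0}^{T-1}e(\phi(j+s_t)).
$$

Let $R=\max\{1,\lfloor n/(2Y)\rfloor\}$, so that $R\asymp n/Y$. The
Fej\'er kernel
$$
\Phi(u)=\frac1R\sum_{|r|<R}\Bigl(1-\frac{|r|}R\Bigr)e(ru)
=\Bigl(\frac{\sin\pi Ru}{R\sin\pi u}\Bigr)^2
$$
is at least $4/\pi^2$ on the support of $g$. By (\ref{count}) and the
Cauchy--Schwarz inequality,
\begin{equation}\label{cauchy}
\Bigl|\sum_{j\in I}g(j\al)U_j\Bigr|^2\ll
Y\sum_{|j|<2n}\Bigl(1-\frac{|j|}{2n}\Bigr)\Phi(j\al)\,|U_j|^2.
\end{equation}
Expand $|U_j|^2$ as an average over pairs $(t,t')$. We have
$\Phi(u)\ll\min\{1,(R\|u\|)^{-2}\}$, so the separation of the points
$j\al$ gives $\sum_{|j|<2n}\Phi(j\al)\ll Y$. The pairs with $t=t'$
therefore contribute $O(Y/T)=O(Y^{2/3})$ to the last sum in
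(\ref{cauchy}).

For $t\neq t'$, the difference $\phi(j+s_t)-\phi(j+s_{t'})$ equals
$H\al j$ plus a constant. Here $H=2\rho(s_t-s_{t'})$ is a nonzero integer
multiple of $d$, and $|H|\ll nY^{-1/6}$; thus $2|H|<n$. Expanding $\Phi$
and summing over $j$, which gives another Fej\'er kernel,
$$
\sum_{|j|<2n}\Bigl(1-\frac{|j|}{2n}\Bigr)\Phi(j\al)\,e(H\al j)
\ll\frac1{nR}\sum_{|r|<R}\|(H+r)\al\|^{-2}.
$$
In the last sum, $|r|\le n/(2Y)<d\le|H|$ because $Y\ge A^6$. So the
integers $H+r$ are nonzero, and both they and their differences are at
most $2|H|$ in absolute value. By (\ref{dioph}), the points $(H+r)\al$
together with $0$ are $(2A|H|)^{-1}$-separated. The right-hand side is
therefore
$$
\ll\frac{A^2H^2}{nR}\ll A^2Y^{2/3}.
$$
Thus (\ref{cauchy}) is $O(A^2Y^{5/3})$, as required. \sq

\subsubsection{\sf Dyadic scales}
The numbers $Y=2^{-s}n>1/4$, where $s=0,1,2,\ldots$, will be called
{\em scales}. Let $w(u)$ be $1$ for $u\le\frac12$, zero for $u\ge1$, and
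linear in between. The even function
$$
\psi_Y(t)\equal w(n\|t\|/Y)-w(2n\|t\|/Y)
$$
is supported in $Y/(4n)\le\|t\|\le Y/n$. The sum of $\psi_Y(t)$ over all
scales equals $1$ when $\|t\|\ge1/(4n)$. Up to bounded constant factors,
\begin{equation}\label{pieces}
\frac Yn\,\psi_Y(t)\cot\pi t\qquad\text{and}\qquad
\frac Yn\,\frac{\psi_Y(t)}{1-e(t)}
\end{equation}
are $Y$-functions, and the first one is odd.

Note that $\sum_Y\min\{1,A/\sqrt Y\}\ll\log A$. Hence, in the notation of
Lemma \ref{ODD},
\begin{equation}\label{cotsum}
\sum_{0<j\le J}\cot\pi(j\al+t)\ll n\log A,
\end{equation}
provided that $\|j\al+t\|\ge1/(4n)$ for all terms. For integral $j$ and
$t=0$, a bound of this kind is in \cite{Lu1}.

\subsection{\bf The q-binomial coefficients}
\subsubsection{\sf Phase and modulus}
Since $q^n=e(\de)$, for $0<i<n$ we have
$$
\frac{1-q^{n-i}}{1-q^i}=-e(\de/2-i\al)\,r_i,\qquad
r_i\equal\frac{\sin\pi(i\al-\de)}{\sin\pi i\al}.
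$$
Put $F_j=r_1\cdots r_j$, $F_0=1$ and $\xi_0=(1+\de-\al)/2$. Then
\begin{align}
\qb{n-1}j&=e(-\al j^2/2+\xi_0j)\,F_j&&(0\le j<n),\label{binom1}\\
\qb nj&=\frac{1-e(\de)}{1-e(j\al)}\,\qb{n-1}{j-1}&&(0<j<n).\label{binom2}
\end{align}

One has $r_i=\cos\pi\de\,(1-\tan\pi\de\,\cot\pi i\al)$. So
$|\de|<\|i\al\|$ implies $0<r_i<2$. Also $r_ir_{n-i}=1$, whence
$r_i>1/2$. Using (\ref{squares}),
$$
\log r_i=-\sin\pi\de\,\cot\pi i\al+\eta_i,\qquad
\sum_{0<i<n}|\eta_i|\ll\theta^2.
$$

\subsubsection{\sf Truncation}
For a scale $Y$ and $0\le j<n$, set
$$
u^Y_j=-\sin\pi\de\sum_{i=1}^j\psi_Y(i\al)\cot\pi i\al,\qquad
F^Y_j=\exp\Bigl(\sum_{i=1}^j\eta_i+\sum_{Y'\le Y}u^{Y'}_j\Bigr),
$$
where $Y'$ runs over scales. Thus $F^Y=F$ for the top scale $Y=n$. Let
$\Var$ denote the total variation in $j$. Lemma \ref{ODD} and
(\ref{count}), applied to the first function in (\ref{pieces}), give
$$
|u^Y_j|\ll\theta\min\{1,A/\sqrt Y\},\qquad \Var u^Y\ll\theta.
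$$
We sum these bounds over the scales and exponentiate. With
$B\equal A^{C\theta}$ for a suitable $C$, the result is
\begin{equation}\label{trunc}
0<F^Y_j\le B,\qquad \Var F^Y\ll B\,\theta\log8Y,\qquad
|F_j-F^Y_j|\ll\frac{BA}{\sqrt Y}.
\end{equation}

\subsubsection{\sf Weyl sums}
We will also use the classical bound for quadratic Weyl sums without a
logarithmic factor; see \cite{HL} and \cite{FJK}. If
$|\beta-r/d|\le d^{-2}$ for coprime integers $r$ and $d\ge1$, and $I$
consists of $L$ consecutive integers, then
\begin{equation}\label{weyl}
\sum_{j\in I}e(\beta j^2+\xi j)\ll\frac L{\sqrt d}+\sqrt d
\end{equation}
with an absolute constant, for all real $\xi$.

For $\phi$ as in Lemma \ref{QUAD} and $1\le L\le n$, it follows that
\begin{equation}\label{weyl2}
\sum_{j\in I}e(\phi(j))\ll\min\{\sqrt n,\ \sqrt{AL}\}.
\end{equation}
Indeed, write $\rho=u/v$ with integers $u\neq0$ and $v>0$. Given $Z\ge1$,
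choose coprime $r,d$ with $1\le d\le Z$ and $|d\rho\al-r|\le1/Z$; then
$\|du\al\|\le v/Z$. For $Z=2vn$, (\ref{dioph}) forces $d|u|\ge n$, so
$d\asymp n$. For $Z=L$, it forces either $d|u|\ge n$ or
$d|u|\ge L/(Av)$, so $L/A\ll d\le L$. In both cases we apply
(\ref{weyl}).

\subsection{\bf Main estimate}
\begin{theorem}\label{ESTIMATE}
Let $\tau\neq1/2$ be rational. For every irrational $\al$, every
convergent $p/n$ of $\al$ with $n\ge2$ and every real $\xi$,
\begin{align*}
(i)\quad&\sum_{0<j<n}\qb nj\,e(\tau\al j^2+\xi j)\ \ll\
A^{C\theta}\,\theta\log A,\\
(ii)\quad&\sum_{0\le j<n}\qb{n-1}j\,e(\tau\al j^2+\xi j)\ \ll\
A^{C\theta}\sqrt n,
\end{align*}
where $\theta$ and $A$ are from (\ref{param}).
\end{theorem}
{\it Proof.} Put $\rho=\tau-1/2\neq0$. In both parts, $\phi(j)$ will
denote $\rho\al j^2+\xi'j$ for a suitable real $\xi'$.

$(i)$ By (\ref{binom1}) and (\ref{binom2}), the absolute value of the sum
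is at most $2\pi|\de|\sum_Y|S_Y|$, where
$$
S_Y=\sum_{0<j<n}e(\phi(j))\,\frac{\psi_Y(j\al)}{1-e(j\al)}\,F_{j-1}.
$$
By (\ref{count}) and (\ref{trunc}), $S_Y\ll nB$, and replacing $F$ by
$F^Y$ changes $S_Y$ by $O(nBA/\sqrt Y)$. After this replacement we sum by
parts, using Lemma \ref{QUAD} for the second function in (\ref{pieces})
and the bound for $\Var F^Y$. This gives
$$
S_Y\ll nB\min\{1,\ AY^{-1/6}\log8Y\}.
$$
There are $O(\log A)$ scales $Y\le A^{12}$, and the larger scales
contribute $O(nB)$ in total. Since $n|\de|=\theta$, claim $(i)$ follows.

$(ii)$ By (\ref{binom1}), the sum equals $\sum_je(\phi(j))F_j$. Let $Y_0$
be the largest scale not exceeding $A^{12}$, and write
$$
F=F^{Y_0}+\sum_{Y>Y_0}G^Y,\qquad G^Y\equal F^Y-F^{Y/2}.
$$
Summation by parts, (\ref{trunc}) and (\ref{weyl2}) show that $F^{Y_0}$
contributes
$$
\ll B\sqrt n\,(1+\theta\log A)\le BA^\theta\sqrt n.
$$
For $Y>Y_0$ we have $|G^Y_j|\ll BA/\sqrt Y$ and $\Var G^Y\ll B\log8Y$.
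Divide the range of $j$ into $O(\sqrt Y)$ intervals of length
$O(n/\sqrt Y)$, and sum by parts on each of them using the second bound
in (\ref{weyl2}). The contribution of $G^Y$ is
$$
\ll\bigl(An/\sqrt Y\bigr)^{1/2}\,(BA+B\log8Y)
\ll B\sqrt n\,A^{3/2}Y^{-1/4}\log8Y.
$$
The sum of these bounds over the scales $Y>A^{12}$ is $O(B\sqrt n)$. \sq

\begin{corollary}\label{COLUMNS}
For each of the four fractions $K_\vep$,
\begin{align*}
y_n&=c_n+c_{n-1}+O(A^{C\theta}\theta\log A),\\
z_n&=c_{n+1}+q^nc_{n-2}+O(A^{C\theta}\theta\log A),\qquad
|y_{n-1}|\ll A^{C\theta}\sqrt n.
\end{align*}
\end{corollary}
{\it Proof.} Use Theorem \ref{COINV} and (\ref{hermite}). By
(\ref{gaussian}), each of the sequences $c_{n-2j}$, $q^jc_{n+1-2j}$ and
$c_{n-1-2j}$ is a sum of at most $64$ terms of the form
$\gamma\,e(4\kappa\al j^2+\xi j)$ with $|\gamma|\le1$. Theorem
\ref{ESTIMATE} applies, since $4\kappa\in\{2/5,\,3/8,\,1/3\}$. The
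displayed main terms are those with $j=0$ and $j=n$. \sq

\section{\sc Divergence}

\subsection{\bf The determinant}
We keep the notation (\ref{param}). Call the convergent $p/n$
{\em singular} if $\vep_n=1$ and $p$ is odd, and {\em regular} otherwise.
For $K(q)$, all convergents are regular. Since $q^{n/2}=(-1)^pe(\de/2)$,
\begin{equation}\label{an}
|a_n|\gg1\ \text{ in the regular case},\qquad
|a_n|\ll1/n\ \text{ in the singular case}.
\end{equation}

\begin{proposition}\label{DET}
One has $|a_1\cdots a_{n-1}|\gg A^{-C\theta}$. If $p/n$ is singular, then
$|a_1\cdots a_{n-1}|\gg A^{-C\theta}\sqrt n$.
\end{proposition}
{\it Proof.} For $0<m<n$, put
$$
t_m=\frac{m\al+1}2,\qquad
t_m'=\frac{mp}{2n}+\frac12=t_m-\frac{m\de}{2n}.
$$
Then $|a_m|=|2\sin\pi t_m|^{\vep_m}$. By (\ref{dioph}),
$$
\|t_m\|\ge\tfrac12\|m\al\|>\max\{\tfrac1{4n},\,|t_m-t'_m|\},\qquad
\|t'_m\|\ge\tfrac1{2n}>|t_m-t'_m|.
$$
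So the ratio $\sin\pi t_m'/\sin\pi t_m$ lies between two positive
absolute constants, and its logarithm equals
$$
-\frac{\pi m\de}{2n}\cot\pi t_m+O(\de^2\|m\al\|^{-2}).
$$
We add these logarithms over the indices $m$ of a given parity. Summation
by parts and (\ref{cotsum}), with $j=m/2$ and $t=1/2$, bound the sum of
the main terms by $O(\theta\log A)$. The errors total $O(\theta^2)$ by
(\ref{squares}). Thus
$$
|a_1\cdots a_{n-1}|=A^{O(\theta)}D_0^{\vep_0}D_1^{\vep_1},\qquad
D_i\equal\prod_{\substack{0<m<n\\ m\equiv i\bmod2}}|1+\zeta^m|,\quad
\zeta=e\Bigl(\frac p{2n}\Bigr).
$$

It remains to evaluate $D_0$ and $D_1$, which is done by pairing complex
conjugate roots of unity. Let $n$ be even, so that $p$ is odd. Then
$D_0^2$ is the product of $|1+z|$ over the roots $z\neq\pm1$ of $z^n=1$,
and $D_1^2$ is the same product over the roots of $z^n=-1$. Hence
$D_0^2=n/2$ and $D_1^2=2$.

Let $n$ be odd. Then $D_0^2$ is the product of $|1+z|$ over the roots
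$z\neq1$ of $z^n=1$, which is $1$. Replacing $m$ by $n-m$ shows that
$D_1^2$ is the product of $|1+(-1)^pz|$ over the same roots. It is $1$
for even $p$ and $n$ for odd $p$.

So $D_0,D_1\ge1$ in all cases, and
$D_0^{\vep_0}D_1^{\vep_1}\ge\sqrt{n/2}$ in the singular case. \sq

\subsection{\bf Main theorem}
\begin{theorem}\label{MAIN}
Let $\al$ be any irrational number.

(i) None of the four continued fractions $K_\vep$ converges generally. In
particular, their approximants have no limit, finite or infinite.

(ii) For the Rogers--Ramanujan fraction, a subsequence of the matrices
$N_n$ converges in $GL_2(\C)$, and the approximants have infinitely many
limit points.
\end{theorem}

By Schur's theorem \cite{Sch}, $K(q)$ converges at a primitive $m$th root
of unity if and only if $5\nmid m$. Together with $(i)$, this gives the
classification stated in the Introduction.

\subsubsection{\sf Proof of (i)}
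There are infinitely many convergents along which $\theta\log A$ is
bounded. If the partial quotients of $\al$ are bounded, all convergents
will do. Otherwise take the indices $k$ for which $b_{k+1}$ exceeds all
earlier partial quotients; then
$\theta\log A\le\log(b_{k+1}+2)/b_{k+1}$.

Let $n$ run through the denominators of these convergents. The implied
constants may now depend on $\al$. Corollary \ref{COLUMNS} gives
\begin{equation}\label{bounded}
|y_n|+|z_n|\ll1,\qquad |y_{n-1}|\ll\sqrt n.
\end{equation}
Passing to a subsequence, we may assume that the convergents are all
regular or all singular. Suppose that $K_\vep$ converges generally to $f$.

{\em The regular case.} The matrices $N_n$ are bounded by
(\ref{bounded}). Also $|\det N_n|=|a_1\cdots a_n|\gg1$ by (\ref{an}) and
Proposition \ref{DET}. Thus $N_n\to N\in GL_2(\C)$ along a subsequence.
By (\ref{approx}), the approximants $f_n,f_{n-1},f_{n-2}$ then tend to
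the three distinct points $N(1),N(\infty),N(0)$. At least two of these
points differ from $f$, which contradicts Lemma \ref{GENERAL}.

{\em The singular case.} By (\ref{recur}) and Proposition \ref{DET},
$$
|\det(y_n,y_{n-1})|=|\det N_{n-1}|\gg\sqrt n.
$$
Comparing with (\ref{bounded}), we obtain
\begin{equation}\label{apart}
|y_n|\asymp1,\qquad |y_{n-1}|\asymp\sqrt n,\qquad
\sigma(f_{n-1},f_{n-2})\gg1.
\end{equation}
On the other hand, (\ref{recur}) and (\ref{an}) give
$$
y_{n+1}=y_n+a_ny_{n-1}=y_n+O(n^{-1/2}),\qquad
a_{n-1}y_{n-2}=-y_{n-1}+O(1).
$$
Therefore $\sigma(f_n,f_{n-1})\to0$ and $\sigma(f_{n-2},f_{n-3})\to0$.
Applying Lemma \ref{GENERAL} to each of these two pairs, we see that both
$f_{n-1}$ and $f_{n-2}$ tend to $f$. This contradicts (\ref{apart}). \sq

\subsubsection{\sf Proof of (ii)}
Only the regular case occurs, so $N_n\to N\in GL_2(\C)$ along a sequence
of indices with $q^n\to1$. Since now $a_{n+j}=q^na_j$, formula (\ref{Nn})
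shows that along this sequence
\begin{equation}\label{restart}
N_n^{-1}N_{n+i}\to N_i\quad\text{for each fixed }\ i\ge0.
\end{equation}
Hence every $N(f_i)$ is a limit point of the approximants.

The set $\{f_i\}$ is infinite. Indeed, $f_{i-2},f_{i-1},f_i,f_{i+1}$ are
the images of $0,\infty,1,1+q^{i+1}$ under $N_i$. Their cross-ratio
determines $q^{i+1}$, which takes infinitely many values. \sq
\smallskip

\rmk For $K(q)$ itself, $|\det N_n|=1$. Neither Proposition \ref{DET} nor
part $(ii)$ of Theorem \ref{ESTIMATE} is needed, so in this case the
proof does not depend on the cited bound (\ref{weyl}).

\section{\sc The case of generic $q$}

In this section $\vep=0$, so $K_\vep=K(q)$.

\subsection{\bf Limiting matrices}
The relations $(R_k)$ give $c_{5j+2}=0$ and
\begin{align*}
c_{5j}&=(-1)^jq^{j(5j+1)/2}c_0,&
c_{5j-1}&=(-1)^jq^{j(5j-1)/2}c_0,\\
c_{5j+1}&=(-1)^jq^{j(5j+3)/2}c_1,&
c_{5j-2}&=(-1)^jq^{j(5j-3)/2}c_1.
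\end{align*}
Consider a sequence of convergents with $\theta\log A\to0$. Let $n=5j+1$
or $n=5j+2$ with $j$ even. Then $q^n\to1$ and $q^{jn/2}=e(j\de/2)\to1$.
In the second case $p$ is odd, so $q^{(j+1)n/2}\to-1$. Corollary
\ref{COLUMNS} gives, respectively,
\begin{align*}
N_n&=\begin{pmatrix}1&q^{-j}\\ q^{j}&0\end{pmatrix}+o(1),
&q^{j}&=q^{-1/5}\,e\Bigl(\frac{p+\de}5\Bigr),\\
N_n&=\begin{pmatrix}0&q^{-j/2}\\ q^{j/2}&1\end{pmatrix}+o(1),
&q^{j/2}&=q^{-1/5}\,e\Bigl(\frac{p+\de}{10}\Bigr).
\end{align*}
At the root of unity $e(p/n)$, the corresponding exact values were
computed by Schur.

Put $G=\mathrm{diag}(q^{1/5},1)$. For $\zeta^5=1$, let
$$
J_\zeta\equal\begin{pmatrix}1&\zeta^{-1}\\ \zeta&0\end{pmatrix},\qquad
J_\zeta^{-1}=\begin{pmatrix}0&\zeta^{-1}\\ \zeta&-1\end{pmatrix}.
$$
If the class of $(p,n)$ modulo $10$ is fixed, we obtain
\begin{equation}\label{schur}
G^{-1}N_nG\ \to\
\begin{cases}
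J_{\zeta},\quad \zeta=e(p/5),&\text{for }\ n\equiv1\bmod10,\\
-J_{\zeta}^{-1},\quad \zeta=-e(p/10),&\text{for }\ n\equiv2\bmod10.
\end{cases}
\end{equation}

\begin{lemma}\label{GROUP}
The five matrices $J_\zeta$ generate a dense subgroup of $PGL_2(\C)$.
\end{lemma}
{\it Proof.} The product $J_1J_\zeta^{-1}$ acts by
$w\mapsto\zeta^2w+1-\zeta$. For $\zeta\neq1$, it is a rotation of order
$5$ about $1/(1+\zeta)$. The commutator of two rotations with different
centers is a translation by some $t\neq0$. Conjugating it by the
rotations, we obtain all translations by $\Z[e(1/5)]\,t$, which is a dense
subgroup of $\C$.

Thus the closure of our group contains the unipotent subgroup fixing
$\infty$. It also contains the one fixing $J_1(\infty)=1$. These two
subgroups generate $PGL_2(\C)$. \sq

\subsection{\bf Density}
\begin{lemma}\label{METRIC}
For almost all $\al$, every primitive vector of $(\Z/10\Z)^2$ is the
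class of $(p,n)$ for an infinite sequence of convergents with
$\theta\log A\to0$.
\end{lemma}
{\it Proof.} Let $\al$ be uniformly distributed between two consecutive
integers. We use two standard facts; see \cite{Kh}. First,
$\log n_k=O(k)$ almost surely. Second, given $b_1,\ldots,b_k$, the tail
$[0;b_{k+1},b_{k+2},\ldots]$ has a density between $1/2$ and $2$ on
$(0,1)$.

The vectors $v_k=(p_k,n_k)$ and $v_{k-1}$ form a basis of $\Z^2$. So the
prescribed class contains $av_k+a'v_{k-1}$, where $a>a'>0$ are coprime
integers taken from a fixed finite list. If
$a/a'=[b_{k+1};b_{k+2},\ldots,b_{k+L}]$, then
$v_{k+L}=av_k+a'v_{k-1}$. Here $L\le L_0$ for an absolute constant $L_0$.

Consider the event that $b_{k+1},\ldots,b_{k+L}$ take these values and
$b_{k+L+1}\ge k\log k$. Given $b_1,\ldots,b_k$, its probability is
$\gg1/(k\log k)$. Let $k$ run over the multiples of $L_0+1$. The sum of
the conditional probabilities diverges, so almost surely infinitely many
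of these events occur, by L\'evy's conditional Borel--Cantelli lemma. For
the corresponding convergents $v_{k+L}$, we have $\theta<1/(k\log k)$ and
$\log A\le\log(n_{k+L}+2)=O(k)$. \sq

\begin{theorem}\label{DENSE}
For almost all $q$ on the unit circle, every element of $PGL_2(\C)$ is a
limit point of the sequence $N_n$. In particular, the approximants of
$K(q)$ are dense in the Riemann sphere.
\end{theorem}
{\it Proof.} Let $\mathcal L\subset PGL_2(\C)$ be the set of limits of
$N_n$ along sequences $n\to\infty$ with $q^n\to1$. It is closed. It is
also a semigroup. Indeed, let $N_n\to g$ and $N_{n'}\to g'$ along two such
sequences. For fixed $n'$, (\ref{restart}) gives $N_{n+n'}\to gN_{n'}$,
while $q^{n+n'}\to q^{n'}$. A diagonal choice of $n$ and $n'$ shows that
$gg'\in\mathcal L$.

For almost all $\al$, Lemma \ref{METRIC} and (\ref{schur}) show that
$G^{-1}\mathcal LG$ contains $J_\zeta$ and $J_\zeta^{-1}$ for all five
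$\zeta$. By Lemma \ref{GROUP}, $\mathcal L=PGL_2(\C)$. The last claim
follows from $f_n=N_n(1)$. \sq

\renewcommand\refname{\sc References}
\begin{thebibliography}{ABJL}

\bibitem[An]{An}
{G.~E.~Andrews},
{\em A polynomial identity which implies the Rogers--Ramanujan
identities}, Scripta Math. 28 (1970), 297--305.

\bibitem[ABJL]{ABJL}
{G.~E.~Andrews}, {B.~C.~Berndt}, {L.~Jacobsen}, and {R.~L.~Lamphere},
{\em The continued fractions found in the unorganized portions of
Ramanujan's notebooks}, Mem. Amer. Math. Soc. 99 (1992), no. 477.

\bibitem[BM1]{BM1}
{D.~Bowman}, and {J.~Mc\,Laughlin},
{\em On the divergence of the Rogers--Ramanujan continued fraction on the
unit circle}, Trans. Amer. Math. Soc. 356 (2004), 3325--3347.

\bibitem[BM2]{BM2}
{D.~Bowman}, and {J.~Mc\,Laughlin},
{\em The convergence behavior of $q$-continued fractions on the unit
circle}, Ramanujan J. 12 (2006), 185--195.

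\bibitem[CO]{CO}
{I.~Cherednik}, and {D.~Orr},
{\em One-dimensional nil-DAHA and Whittaker functions},
arXiv preprint (2011); Parts I and II, Transform. Groups 17 (2012) and
18 (2013).

\bibitem[CN]{CN}
{E.-A.~Ciolan}, and {R.~A.~Neiss},
{\em Convergence properties of the classical and generalized
Rogers--Ramanujan continued fraction}, Res. Number Theory 1 (2015).

\bibitem[FJK]{FJK}
{H.~Fiedler}, {W.~Jurkat}, and {O.~K\"orner},
{\em Asymptotic expansions of finite theta series},
Acta Arith. 32 (1977), 129--146.

\bibitem[GIS]{GIS}
{K.~Garrett}, {M.~E.~H.~Ismail}, and {D.~Stanton},
{\em Variants of the Rogers--Ramanujan identities},
Adv. in Appl. Math. 23 (1999), 274--299.

\bibitem[HL]{HL}
{G.~H.~Hardy}, and {J.~E.~Littlewood},
{\em Some problems of Diophantine approximation II},
Acta Math. 37 (1914), 193--239.

\bibitem[Ja]{Ja}
{L.~Jacobsen},
{\em General convergence of continued fractions},
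Trans. Amer. Math. Soc. 294 (1986), 477--485.

\bibitem[Kh]{Kh}
{A.~Ya.~Khinchin},
{\em Continued fractions}, University of Chicago Press, 1964.

\bibitem[Lu1]{Lu1}
{D.~S.~Lubinsky},
{\em The size of $(q;q)_n$ for $q$ on the unit circle},
J. Number Theory 76 (1999), 217--247.

\bibitem[Lu2]{Lu2}
{D.~S.~Lubinsky},
{\em Rogers--Ramanujan and the Baker--Gammel--Wills (Pad\'e) conjecture},
Ann. of Math. 157 (2003), 847--889.

\bibitem[Sch]{Sch}
{I.~Schur},
{\em Ein Beitrag zur additiven Zahlentheorie und zur Theorie der
Kettenbr\"uche}, Sitzungsber. Preuss. Akad. Wiss. Phys.-Math. Kl.
(1917), 302--321.

\end{thebibliography}

\end{document}
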